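\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dd}{\mathbf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title[Restricted projections in $\R^4$]{Restricted projections in $\R^4$ and Kakeya sets of curves in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_\theta$ be any analytic family of linear maps on $\R^n$, $n\leq4$. We determine the sharp almost sure lower bound for $\dH\pi_\theta(E)$ in terms of $\dH E$, for Borel sets $E$. In particular, Marstrand's theorem holds for the family as soon as it holds for linear subspaces. This proves two conjectures of Du in dimension four. The result comes from a nonlinear projection theorem, which also shows that curved Kakeya sets for a generic phase function in $\R^3$, and Kakeya and Nikodym sets in a generic Riemannian three-manifold, have Hausdorff dimension three.
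\end{abstract}

\maketitle

\section{Introduction}

Let $\Theta\subset\R^k$ be open and connected, and let $\pi_\theta:\R^n\to\R^m$ be linear maps depending analytically on $\theta\in\Theta$. For an integer $0\leq j\leq n$, put
\[
 \varrho(j):=\min_{\dim W=j}\ \max_{\theta\in\Theta}\ \dim\pi_\theta(W),
\]
where $W$ runs over linear subspaces, and extend $\varrho$ to $[0,n]$ by linear interpolation. An example to keep in mind is
\begin{equation}\label{eq:example}
 \pi_t(x)=(x_1+tx_3+t^2x_4,\ x_2+t^2x_3-t^3x_4),
\end{equation}
for which $\varrho(\alpha)=\min\{\alpha,2\}$.

\begin{theorem}\label{thm:main}
Let $n\leq4$ and let $E\subset\R^n$ be a Borel set. Then
\[
 \dH\pi_\theta(E)\geq\varrho(\dH E)
\]
for almost every $\theta\in\Theta$. In particular, $\dH\pi_\theta(E)=\min\{\dH E,m\}$ holds almost everywhere for every Borel set $E$ if and only if it does so for every linear subspace $E$.
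\end{theorem}

The bound is sharp for every family and every value $\alpha\in[j,j+1]$ of the dimension. Indeed, $\varrho(j+1)-\varrho(j)$ is $0$ or $1$. In the first case take $E$ inside an extremal $(j+1)$-plane. In the second take the product of an extremal $j$-plane with a set of dimension $\alpha-j$.

We deduce Theorem~\ref{thm:main} from a statement about measures and nonlinear maps. Let $\Omega\subset\R^4$ be open, let $I$ be an open interval, and let $\Phi:\Omega\times I\to\R^2$ be smooth. Write $\Phi_t=\Phi(\cdot,t)$. We say that $\Phi$ is of \emph{finite type} if $\det\partial_x(\Phi,\partial_t\Phi)$ never vanishes and, for all $x\in\Omega$ and all linearly independent $w_1,w_2\in\R^4$, the function
\begin{equation}\label{eq:type}
 t\longmapsto\det\big[\partial_x\Phi(x,t)w_1,\ \partial_x\Phi(x,t)w_2\big]
\end{equation}
has no zero of infinite order.

\begin{theorem}\label{thm:measure}
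Let $\Phi$ be of finite type, let $0<\alpha\leq2$, and let $\mu$ be a finite Borel measure on $\Omega$ with $\mu(B(x,r))\lesssim r^\alpha$ for all balls. Then, for almost every $t\in I$, the measure $\Phi_{t\#}\mu$ vanishes on every Borel set of Hausdorff dimension less than $\alpha$.
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:measure}]
We use the theorem of Gan, Guo and Wang \cite{GGW}: if $\xi$ is a smooth curve in $\R^r$ with nonvanishing Wronskian, then the projection of a Borel set of dimension $\alpha$ onto $\operatorname{span}\{\xi(t),\dots,\xi^{(j-1)}(t)\}$ has dimension $\min\{\alpha,j\}$ for almost every $t$.

We may assume that $E$ is compact. Put $\alpha=\dH E$. If $\omega_1,\dots,\omega_k$ are rationally independent, the curve $t\mapsto\theta+\epsilon(\sin\omega_1t,\dots,\sin\omega_kt)$ is dense in a cube, so restricting the family to it does not change $\varrho$. By Fubini's theorem we may therefore take $k=1$. We work on small intervals, away from a discrete set of parameters, and may assume that each $\pi_t$ is onto and $0<m<n$. We may also assume that the kernels have trivial intersection. Indeed, dividing by a common kernel of dimension $j$ shifts $\varrho$ by $j$ and lowers $\dH E$ by at most $j$.

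Let $U$ be the span of the kernels and $r=\dim U\geq2$. For almost every $t$,
\begin{equation}\label{eq:old}
 \dH\pi_t(E)\geq\max\big\{\alpha-(n-m),\ \min\{\alpha,1\},\ \min\{\alpha,r-1\}-(n-m-1)\big\}.
\end{equation}
The first bound is trivial. For the second, apply \cite{GGW} with $j=1$ to an analytic section of $(\ker\pi_t)^\perp$ whose values span $\R^n$. For the third, take an analytic section $e(t)\in\ker\pi_t$ whose values span $U$. By the Marstrand--Mattila theorem \cite{Mattila}, some linear retraction onto $U$ maps $E$ to a set of dimension $\min\{\alpha,r\}$. The hyperplanes $e(t)^\perp\subset U$ osculate the dual curve of $e$. Hence the image of $E$ in $\R^n/\R e(t)$ has dimension at least $\min\{\alpha,r-1\}$ for almost every $t$, which gives the third bound.

Since $\varrho(r)\leq r-(n-m)$, the estimate \eqref{eq:old} proves the theorem when $m=1$ or $m=n-1$. It also covers $(n,m)=(4,2)$ with $\varrho(2)=1$, because then either $\varrho(3)=1$ or $r=4$.

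Finally let $(n,m)=(4,2)$ and $\varrho(2)=2$. If $\det(\pi_t,\pi_t')\not\equiv0$, then $\Phi(x,t)=\pi_t(x)$ is of finite type away from a discrete set of $t$, and we apply Theorem~\ref{thm:measure} and Frostman's lemma. Otherwise, as in \cite{Du1}, there is a nonzero analytic section $\xi$ of $(\ker\pi_t)^\perp$ with $\xi'\in(\ker\pi_t)^\perp$. Its direction is not constant, since $\varrho(3)=2$. Thus $(\ker\pi_t)^\perp=\operatorname{span}\{\xi,\xi'\}$, the values of $\xi$ span $\R^4$, and \cite{GGW} applies with $j=2$.
\end{proof}

Theorem~\ref{thm:measure} also settles the generic case of two Kakeya problems for curves.

\begin{corollary}\label{cor:kakeya}
Let $\Phi$ be of finite type and let $E\subset\Omega$ be Borel. If a Borel set $G\subset\R^3$ meets the graph of $\Phi(x,\cdot)$ in positive length for every $x\in E$, then $\dH G\geq1+\min\{\dH E,2\}$. In particular, $\dH G=3$ in the following situations.
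\begin{enumerate}
\item[(a)] Let $\phi(x,t;\xi)$, with $x,\xi\in\R^2$, be a smooth phase with $\det\partial_x\partial_\xi\phi\neq0$. Along each curve $\{\nabla_\xi\phi(\cdot\,;\xi)=v\}$ put $M(t)=\nabla^2_\xi\phi$. Assume that $\det M'(t)\neq0$ and that $1,M_{11},M_{12},M_{22},\det M$ have linearly independent Taylor series at each $t$. The set $G$ contains an arc of such a curve for every $\xi$ in a nonempty open set.
\item[(b)] On a Riemannian three-manifold, assume that $\operatorname{Ric}(e_1,e_2)$ has no zero of infinite order whenever $e_1,e_2$ are parallel orthonormal fields normal to a geodesic. The geodesics meeting $G$ in positive length form a family of dimension at least two, as they do for Kakeya and Nikodym sets.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\mu$ be a Frostman measure on $E$ of exponent $\alpha<\min\{\dH E,2\}$. By Fubini's theorem, the slice of $G$ at height $t$ has positive $\Phi_{t\#}\mu$-measure for a set of $t$ of positive measure. Almost all of these slices have dimension at least $\alpha$, so $\dH G\geq1+\alpha$. It remains to check that the families in (a) and (b) are locally of finite type.

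In (a), the variation of a curve is $\dot v-M(t)\dot\xi$, up to an invertible matrix factor. So $\det M'\neq0$ gives the first condition, and \eqref{eq:type} is a nonvanishing multiple of
\[
 \det(V-M\Xi)=\det V-\operatorname{tr}(M\,\Xi\operatorname{adj}V)+\det\Xi\det M,
\]
where the $4\times2$ matrix with blocks $\Xi,V$ has rank two. A zero of infinite order would force $\det V=\det\Xi=0$ and would make $\Xi\operatorname{adj}V$ antisymmetric. Being singular, this matrix would be zero. Then all six minors would vanish, which is impossible.

In (b), normal Jacobi fields satisfy $J''=-RJ$ in a parallel frame. Suppose that $J_1,J_2$ are independent and $J_1\wedge J_2$ vanishes to infinite order at a point. As formal power series, $J_i=f_iw$ with $w=(\cos\varphi,\sin\varphi)$, and
\[
 2f_i'\varphi'+f_i\big(\varphi''+\langle Rw,w^\perp\rangle\big)=0,\qquad i=1,2.
\]
The Wronskian of $f_1,f_2$ is a nonzero series. Hence $\varphi'=0$ and $\operatorname{Ric}(w,w^\perp)=\langle Rw,w^\perp\rangle=0$ to infinite order, contrary to the assumption.
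\end{proof}

Restricted projections along curves in $\R^3$ were the subject of a conjecture of F\"assler and Orponen \cite{FO}, solved in \cite{KOV,PYZ,GGGHMW}. Osculating spaces of non-degenerate curves in $\R^n$ were treated in \cite{GGW}, and Jeon and Oh \cite{JO} proved the corresponding positive-measure theorem. As the deduction above shows, \cite{GGW} suffices unless $(n,m)=(4,2)$. But a typical curve of planes in $\R^4$ does not osculate any curve. Du \cite{Du1} conjectured both assertions of Theorem~\ref{thm:main}, for one-parameter families and all $n$. For polynomial curves of planes in $\R^4$ with $\varrho(2)=2$ and for $\dH E=2$, he obtained the lower bound $1+\epsilon$, with $6/5$ for \eqref{eq:example}. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} proved Marstrand's theorem for generic two-parameter families of planes in $\R^4$. We do not treat $n\geq5$, and we do not obtain positive measure when $\dH E>2$.

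The hypothesis in (a) is the finite contact order condition of Dai, Gong, Guo and Zhang \cite{DGGZ}. It holds for generic phases, for which the known bound was $2+1/7$ \cite{DGGZ,GLX}. Nadjimzadah obtained $2.348\ldots$ for an open class of translation-invariant phases \cite{Nad1}, and derived full dimension for a dense class of families from the linear Kakeya conjecture in all dimensions \cite{Nad3}. The hypothesis in (b) is the finite order form of Sogge's chaotic curvature condition \cite{Sogge}. Dai, Gong and Guo \cite{DGG} showed that it is generic, and obtained $2+1/11$ for Kakeya sets in generic analytic manifolds. Some hypothesis is needed: curved Kakeya sets may have dimension $2$ \cite{Bourgain} or $5/2$ \cite{Du2}.

Our main external input is the theorem of Wang and Zahl \cite{WZ} on straight tubes. Du suggested adapting its proof to curves. We use only its statement. Curves can be straightened in thin regions, and Nadjimzadah \cite{Nad2} used this for sticky sets under Bourgain's condition. For general sets the difficulty is that overlap between curves need not be visible inside any region fixed in advance. We therefore let the overlap select the regions. If Theorem~\ref{thm:measure} fails, many curves pass through a typical point, and near that point they lie in a thin piece of surface, which we call a plate. As long as the curves near a plate can be straightened, the Wang--Zahl theorem produces a longer plate. By the finite type condition this must stop, and it can stop only because of one of two classical invariants of the differential equation of the curves \cite{Fels}. We then vary the thickness of the plate and the angle between the curves, and show that neither invariant can stop the process at a typical pair of scales.

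Path geometries were brought into the curved Kakeya problem in \cite{GGNSZ}. Submodular branching functions of several scales were used for incidence problems in \cite{CPZ}.

\subsection*{Notation and parameters}

The notation $A\lesssim B$ allows a constant depending on $\Phi$, $\mu$ and the parameters $\beta,N,s_0,D$, which are fixed in Subsection~\ref{sub:disc}. Constants $C$ have the same dependence. The exponents $a,b,s$ describe a thickness $\delta^a$, an angle $\delta^b$ and a length of time $\delta^s$. We always write $c=b+s$, so that $\delta^c$ is the corresponding width. The small parameter $\eta>0$ is chosen last.

\section{Preliminaries}

The proof compares many scales and many conditionings. To do all the pigeonholing at once we use Hrushovski's coarse dimension, recalled in Subsection~2.1. It obeys the same rules as Shannon entropy divided by $\log(1/\delta)$. In Subsection~2.2 we put the Wang--Zahl theorem in this language.

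\subsection{Coarse dimension}

Consider the structure $(V_{\omega+\omega},\in)$, with a well-ordering and with constants for the fixed data. It contains the real numbers and all the sets and functions that we need. Pass to a nonprincipal ultrapower over $\mathbb N$, which is countably saturated, and add a constant for a number $\delta=2^{-\nu}$ with $\nu$ an infinite integer. For elements $x,y$ of the ultrapower, set
\[
 \dd(x\mid y):=\inf\Big\{\operatorname{st}\frac{\log\#A}{\log(1/\delta)}:\ x\in A,\ A\text{ hyperfinite and definable from }y\Big\},
\]
where $\operatorname{st}$ is the standard part. We write $\dd(x)$ when there is no condition.

One more limit will absorb errors that tend to zero. An \emph{object} is a sequence $x=(x^{(i)})_{i\in\mathbb N}$ of elements with $\dd(x^{(i)})$ bounded. Elements are regarded as constant sequences, and operations act termwise. We put $\dd(x\mid y)=\lim_i\dd(x^{(i)}\mid y^{(i)})$, with limits taken along a fixed nonprincipal ultrafilter. We write $A\la B$ if $A^{(i)}\leq\delta^{-\epsilon_i}B^{(i)}$ for almost all $i$, with rational numbers $\epsilon_i\to0$, and $A\approx B$ if $A\la B\la A$. For such quantities, $O(B)$ denotes a term of size $\la B$. Exponents are always standard real numbers.

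We say that $y$ \emph{determines} $x$ if $\dd(x\mid y)=0$. This holds if $x$ is definable from $y$ up to $\la1$ choices. We use three rules.
\begin{enumerate}
\item[(D1)] $\dd(x,y\mid z)=\dd(x\mid y,z)+\dd(y\mid z)$ and $\dd(x\mid y,z)\leq\dd(x\mid z)$.
\item[(D2)] Given $x,y,z$, there is a \emph{copy $x'$ of $x$ over $y$, independent of $z$}. This means that $(x',y)$ satisfies the same formulas as $(x,y)$, and hence the same estimates and dimension identities, and that $\dd(x'\mid y,z)=\dd(x\mid y)$.
\item[(D3)] If finitely many estimates with parameters $y$ are satisfied by some $x$, then they are satisfied by an object determined by $y$.
\end{enumerate}
For (D1) and (D2), apply \cite[Section~2]{BB} or \cite[Section~2]{Hr} termwise. The continuity assumed there holds because cardinality is definable in our structure. For (D3), take the least solution in each term. By (D1), if $w$ is determined by $(x,z)$ and also by $(y,z)$, then
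\begin{equation}\label{eq:submod}
 \dd(x,y\mid z)\leq\dd(x\mid z)+\dd(y\mid z)-\dd(w\mid z).
\end{equation}

We round $\delta^r$ to a power of two. This number has dimension zero and may be used freely as a parameter. For a point $x$, let $x_r$ be the dyadic cube of side $\delta^r$ containing it. For a real object $y$, the function $r-\dd(y_r\mid\Pi)$ is nondecreasing. Hence a bound $\dd(y_a\mid y_c,\Pi)\geq a-c-\epsilon$ passes to every subrange of $[c,a]$. We call $y$ \emph{generic in $y_c$ over $\Pi$} if $\dd(y_r\mid y_c,\Pi)>0$ for all $r>c$.

We use two elementary facts about a polynomial of degree at most $D$ without comment. Differentiating it costs at most the reciprocal of the corresponding side of a box. Dilating the box by $\delta^{-\eta}$ costs at most $\delta^{-D\eta}$. Both hold up to constants.

\begin{lemma}[Values of polynomials]\label{lem:poly}
Let $Q$ be a polynomial in one variable, of degree at most $D$, determined by $\Pi$. If $y$ is generic in $y_c$ over $\Pi$, then $|Q(y)|\approx\sup_{y_c}|Q|$. If $\dd(y_a\mid y_c,\Pi)\geq a-c-\epsilon>0$, then $|Q(y)|\ga\delta^{D\epsilon}\sup_{y_c}|Q|$.
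\end{lemma}

\begin{proof}
If $y$ is within $\delta^r$ of a complex root of $Q$, then $\Pi$ determines $y_r$. So the distance from $y$ to each root is $\ga\delta^c$ in the first case and $\ga\delta^{c+\epsilon}$ in the second. Now factor $Q$.
\end{proof}

\subsection{Straight tubes}

The following is the main estimate of \cite{WZ}; see also \cite{GWZ}. The case of large $\Delta$ follows from the case $\Delta\leq\rho^{-\eta}$ by random sampling.

\begin{theorem}[Wang--Zahl]\label{thm:WZ}
For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small $\rho$. Let $\mathbb T$ be a finite set of $\rho$-tubes of unit length in a fixed ball in $\R^3$, with subsets $Y(T)\subset T$ satisfying $|Y(T)|\geq\rho^\eta|T|$. Let $\Delta$ be the maximum of $|K|^{-1}\sum_{T\subset K}|T|$ over convex sets $K$. Then $|\bigcup Y(T)|\geq\rho^\epsilon\Delta^{-1}\sum|T|$.
\end{theorem}

\begin{lemma}[Prisms]\label{lem:prism}
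Let $\lambda>0$, let $L:\R\to\R^2$ be an affine map with coefficients $\la1$, and let $T\in[0,1]$ satisfy $\dd(T_\lambda\mid L,\Pi)=\lambda$. Then there is a pair $W=(L_0,B)$, where $L_0$ is affine and $B$ is a centered rectangle with sides $\approx\delta^{\lambda_1},\delta^{\lambda_2}$ for some $0\leq\lambda_1\leq\lambda_2\leq\lambda$, such that:
\begin{enumerate}
\item[(i)] $L-L_0$ maps $[0,1]$ into $B$;
\item[(ii)] $W$ is determined by $(L,\Pi)$, and also by $(T_\lambda,L(T)_\lambda,\Pi)$;
\item[(iii)] $\dd(L(T)_\lambda\mid T_\lambda,W,\Pi)=2\lambda-\lambda_1-\lambda_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=\delta^\lambda$ and $Z=T_\lambda\times L(T)_\lambda$. We argue termwise, with $\epsilon=\epsilon_i$ tending to zero slowly. Let $A\ni Z$ be a set of at most $\delta^{-\dd(Z\mid\Pi)-\epsilon}$ cubes of side $\rho$, definable from $\Pi$. Consider the tubes of vertical radius $\delta^{-2\epsilon}\rho$ around graphs over $[0,1]$ of affine maps with coefficients in $\rho\mathbb Z\cap[-\delta^{-\epsilon},\delta^{-\epsilon}]$. Let $\mathbb T$ consist of those containing cubes of $A$ above at least $\delta^\epsilon\rho^{-1}$ different intervals. The tube obtained by rounding $L$ belongs to $\mathbb T$, because its set of intervals is definable from $(L,\Pi)$ and contains $T_\lambda$.

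We use the greedy factoring of \cite{WZ}. Apply Theorem~\ref{thm:WZ}, after a vertical rescaling by $\delta^\epsilon$, to any nonempty $\mathbb T'\subset\mathbb T$. It gives a convex set $K$ containing a proportion $\ga|K|/(\rho^3\#A)$ of $\mathbb T'$. We may take $K$ to be the convex hull of these tubes. Starting from $\mathbb T$, remove the tubes in $K$ and repeat. The proportions add up to at most $1+\log\#\mathbb T$. Thus $\mathbb T$ is covered by a family of convex sets, definable from $\Pi$, of total volume $\la\rho^3\#A$.

Let $K$ be the first of these sets that contains the tube of $L$, and write $|K|\approx\rho^3\delta^{-v}$. Counting the members of the family with comparable volume gives
\[
 \dd(K\mid\Pi)\leq\dd(Z\mid\Pi)-v.
\]
Let $L_0$ be the axis of the first tube in $K$. Let $B$ be a rectangle containing $\{w:(0,w)\in K-K\}$ and of comparable area, chosen definably. Then (i) holds. Also $|B|\lesssim|K-K|\lesssim|K|$, so $3\lambda-\lambda_1-\lambda_2\leq v$. Consequently
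\[
 \dd(Z\mid\Pi)\leq\dd(W,Z\mid\Pi)\leq\dd(K\mid\Pi)+\lambda+(2\lambda-\lambda_1-\lambda_2)\leq\dd(Z\mid\Pi).
\]
Equality holds throughout, which gives (ii) and (iii).
\end{proof}

\section{Arcs and plates}

From now on we suppose that Theorem~\ref{thm:measure} fails. We first extract a typical curve $X$ and a typical time $t$. We then show that at most one arc through the corresponding point can be filled by the projected set. Finally we define plates and reduce the theorem to two propositions, proved in Sections~4 and~5.

\subsection{Discretization}\label{sub:disc}

The theorem is local in $(x,t)$. After localizing and changing variables, we may assume that $t\in[0,1]$, that the curves $Y(u)=\Phi(x,u)$ solve
\[
 Y''=F(u,Y,Y')
\]
with $F=(F_1,F_2)$ smooth and compactly supported, and that $x=(Y(0),Y'(0))$. By compactness there is $N$ such that
\begin{equation}\label{eq:typeN}
 \sum_{k=0}^N\big|\partial_u^k\det[\partial_x\Phi\,w_1,\partial_x\Phi\,w_2]\big|\gtrsim|w_1\wedge w_2|
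\end{equation}
for $u\in[0,1]$ and $x$ near the support of $\mu$.

By the mass distribution principle and the Borel--Cantelli lemma, there is $\beta_0<\alpha$ such that, for infinitely many $\nu$, the set
\[
 \big\{(x,t):\Phi_{t\#}\mu\big(B(\Phi(x,t),2^{-\nu})\big)\geq2^{-\beta_0\nu}\big\}
\]
has $(\mu\times dt)$-measure at least $\nu^{-2}$. Take an infinite such $\nu$, put $\delta=2^{-\nu}$, and round $(x,t)$ to the $\delta$-grid. There is a point $(X,t)$ in the rounded set for which, with $Y=\Phi(X,t)$,
\begin{equation}\label{eq:point}
 \dd(t\mid X)=1,\qquad \dd(X_r)\geq\alpha r\quad(0\leq r\leq1),\qquad \dd(Y_1\mid t)\leq\beta_0.
\end{equation}
Indeed, the last bound holds at every point of the set. The first two, for rational $r$, require only that we avoid countably many definable sets, each of measure at most a positive power of $\delta$. This is possible by saturation.

We write $(y(u),z(u))$ and $(p(u),q(u))$ for the position and velocity of the curve $X$ at time $u$, and omit the argument when $u=t$. The letters $t,y,p$ also serve as names of coordinates. Define the Lipschitz functions
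\[
 h(a):=\dd(Y_a\mid t),\qquad H(a,b):=\dd(Y_a,X_b\mid t).
\]
Fix $\beta\in(\beta_0,\alpha)$, so that $\beta<2$. Let $\cA$ be the set of $a\in(0,1)$ such that
\begin{equation}\label{eq:sparse}
 \dd(Y_a\mid Y_r,t)=h(a)-h(r)\leq\beta(a-r),\qquad0\leq r\leq a.
\end{equation}
The Lipschitz function $\min_{r\leq a}(h(r)-\beta r)$ is nonconstant, and is locally constant off $\cA$. So $\cA$ has positive measure.

For $a\in\cA$ we have $H(a,0)\leq\beta a<\alpha a\leq H(a,a)$. Thus $\partial_bH(a,b)>0$ for a set of $b\in(0,a)$ of positive measure. Given $(Y_a,t)$, the objects $X_r$ and $(p_r,q_r)$ determine each other for $r\leq a$. After interchanging $y$ and $z$ if necessary, we obtain a set $\cG$ of positive area, consisting of pairs $(a,b)$ with $a\in\cA$ and $0<b<a$, for which
\begin{equation}\label{eq:active}
 \dd(p_r\mid X_b,Y_a,t)>0\qquad\text{for all }r>b.
\end{equation}
This says that many curves through a typical point make angles about $\delta^b$. Shrinking $\cG$, we may assume that for some $s_0>0$ all its points satisfy
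\[
 b>s_0,\qquad a-b>(N+1)s_0,
\]
and that they are all density points of $\cG$ and points of differentiability of $H$.

Fix an integer $D\geq N+3+4/s_0$. A polynomial is \emph{admissible} if it has degree at most $D$ and coefficients $\la1$. The smooth functions below have all derivatives $\la1$ and are studied on boxes with sides at most $\delta^{s_0/2}$. We identify them with their Taylor polynomials of degree $D$. The error is $O(\delta^2)$ in $C^{N+3}$ and never matters.

\subsection{Full arcs}

Let $c<a$. An admissible polynomial $g$ in one variable is an \emph{$\epsilon$-full arc at scales $(a,c)$} if
\[
 |z-g(y)|\la\delta^{a-\epsilon},\qquad\dd(y_a\mid g,y_c,t)\geq a-c-\epsilon.
\]

\begin{lemma}[Uniqueness of full arcs]\label{lem:unique}
Let $a\in\cA$. If $g_1,g_2$ are $\epsilon$-full arcs at scales $(a,c)$, then $|g_1-g_2|\la\delta^{a-C\epsilon}$ on $y_c$, where $C$ depends only on $\beta$ and $D$. The same holds with $(X,t)$ replaced by a copy.
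\end{lemma}

\begin{proof}
We may assume $\epsilon>0$. Let $K$ be a large integer and put $r=K\epsilon$. Suppose that $g=g_2-g_1$ satisfies $\sup_{y_c}|g|\ga\delta^{a-Kr}$. We will show that the arcs $g_2$ issuing from the points of $g_1$ sweep out an almost two-dimensional set, contrary to \eqref{eq:sparse}.

Let $Q(u)$ be obtained from $g(y+u)-g(y)$ by deleting the coefficients smaller than $\delta^2$ and rounding the others to relative precision $\delta^r$. Then $\dd(Q)\leq Dr$. For $2\leq i\leq K$, put $a_i=a-ir$ and define $c_i$ by
\[
 \sup_{|u|\leq\delta^{c_i}}|Q(u)|\approx\delta^{a_i}.
\]
Since $Q$ is admissible and $Q(0)=0$, we have $c\leq c_i\leq a_i$ and $c_i-c_{i+1}\geq r/D$. Put $\Pi_i=(g_1,Q,y_{c_i},t)$ and $e_i=r-\dd(y_{c_i+r}\mid\Pi_i)$. The ranges $[c_i,c_i+r]\subset[c,a]$ overlap at most $D+1$ times. Since $g_1$ is $\epsilon$-full,
\[
 \sum_ie_i\leq(D+1)(\epsilon+Dr).
\]

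Fix $i$. Let $Y'=(y',z')$ be a copy of $Y$ over $(g_2,y_{c_i},t)$, independent of $(X,g_1,Q)$. Then
\begin{gather}
 z'-g_1(y')=Q(y'-y)+O(\delta^{a_i+r}),\label{eq:sweep}\\
 \dd(y'_a\mid X,\Pi_i)\geq a-c_i-\epsilon.\label{eq:yprime}
\end{gather}
By Lemma~\ref{lem:poly}, the derivative of $Q$ at $y'-y$ has size $\ga\delta^{a_i-c_i+D\epsilon}$. So, by \eqref{eq:sweep}, the data $(Y'_{a_i+r},\Pi_i)$ confine $y$ to boundedly many intervals of length $\la\delta^{c_i+r-D\epsilon}$. Also $(y'_{a_i},g_1)$ determines $Y'_{a_i}$. Using \eqref{eq:yprime} in the last step, we get
\begin{align*}
 h(a_i+r)-h(a_i)&\geq\dd(Y'_{a_i+r}\mid y'_{a_i},\Pi_i)\\
 &\geq\dd(y_{c_i+r},y'_{a_i+r}\mid\Pi_i)-(a_i-c_i)-D\epsilon\\
 &\geq2r-e_i-(D+1)\epsilon.
\end{align*}
Summing over $i$ and applying \eqref{eq:sparse} gives
\[
 \beta Kr\geq2(K-1)r-(D+1)K\epsilon-D(D+1)r.
\]
Since $K\epsilon=r$ and $\beta<2$, this is false for large $K$. The lemma follows with $C=K^2$.
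\end{proof}

\subsection{Plates}

Fix $(a,b)\in\cG$. Subtract from every solution the one whose initial data are the corner of $X_b$, and keep the same notation. Now $F$ is determined by $X_b$, it has bounded derivatives, and $F(u,0,0)=0$. The position, velocity and acceleration of $X$ are $\lesssim\delta^b$. Given $(X_b,t)$, dyadic cubes in the old and new coordinates determine each other. Arcs belonging to different values of $b$ are always compared in the original coordinates.

Let $\cD=\partial_t+p\partial_y$. For an admissible polynomial $f(t,y)$, put $\zeta(u)=z(u)-f(u,y(u))$ and
\[
 \cE_f(t,y,p):=(F_2-f_yF_1)\big(t,(y,f),(p,\cD f)\big)-\cD^2f.
\]
This function measures how fast solutions tangent to the graph of $f$ leave it:
\begin{equation}\label{eq:zeta}
 \zeta''(u)=\cE_f(u,y(u),p(u))+O(|\zeta(u)|+|\zeta'(u)|).
\end{equation}
For $s_0\leq s\leq a-b$ and $c=b+s$, let
\[
 \cB_s:=t_s\times y_c\times[-\delta^b,\delta^b].
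\]
This box is determined by $(X,t_s)$, since $y(u)$ varies by $\lesssim\delta^c$ on $t_s$. We call $f$ an \emph{$s$-plate} for $(a,b)$ if:
\begin{enumerate}
\item[(P1)] $|\zeta(t)|\la\delta^a$ and $|\zeta'(t)|\la\delta^{a-s}$;
\item[(P2)] $|\cE_f|\la\delta^{a-2s}$ on $\cB_s$;
\item[(P3)] $f$ is determined by $(X,t_s)$, and also by $(X_b,Y_a,t)$;
\item[(P4)] $\dd(y_a\mid f,X_b,y_c,t)=a-c$.
\end{enumerate}
By \eqref{eq:zeta} and Gr\"onwall's inequality, the bounds in (P1) hold on all of $t_s$. If $c<a$, then $f(t,\cdot)$ is a $0$-full arc at scales $(a,c)$. The constant obtained by rounding $z$ to a multiple of $\delta^a$ is an $(a-b)$-plate, with $|\cE_f|\la\delta^b$.

Suppose that $f,g$ are admissible, with $|f|+|f_t|\la\delta^b$ and $|g|\la\delta^r$ on $t_s\times y_c$. Then the term $F_1$ in $\cE_f$ is $O(\delta^b)$, and the definition gives
\begin{equation}\label{eq:perturb}
 \cE_{f+g}=\cE_f-\cD^2g+O(\delta^{r-s})\qquad\text{on }\cB_s.
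\end{equation}
The assumption on $f$ holds whenever $|\zeta|+|\zeta'|\la\delta^b$ on $t_s$, which will always be the case.

\begin{lemma}[Plates are short]\label{lem:short}
If there is an $s$-plate, then $s>s_0$.
\end{lemma}

\begin{proof}
Consider the solutions tangent to the graph of $f$ at time $t$, with first coordinates of position and velocity $y+v_1$ and $p+v_2$, where $|v_1|\leq\delta^c$ and $|v_2|\leq\delta^b$. By (P2) and \eqref{eq:zeta}, they all satisfy $|\zeta|\la\delta^a$ on $t_s$. Hence $|\partial_v\zeta|\la\delta^{a-c}$ there. At $v=0$, the Jacobian $\det\partial_v(y,z)=\det\partial_v(y,\zeta)$ is therefore $O(\delta^{a-c})$ on $t_s$, and its first $N$ time derivatives are $O(\delta^{a-c-Ns})$. The two variations of the initial data have wedge product $\gtrsim1$. So \eqref{eq:typeN} gives $a-b\leq(N+1)s$.
\end{proof}

The next lemma is the $L^2$ argument of Kaufman and C\'ordoba, carried out inside a surface.

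\begin{lemma}[Transport]\label{lem:transport}
Let $0<s<a\leq1$. Suppose that $\Pi$ determines $X_b$, a time $u$, and an admissible $f$ with $|\zeta(u)|\la\delta^a$ and $|\zeta'(u)|\la\delta^{a-s}$. Suppose also that $\dd(y(u)_a\mid\Pi)\geq a-m$. If $v\in u_s$ is a point of the $\delta$-grid with $\dd(v\mid X,\Pi)=1-s$, then $\dd(y(v)_a\mid\Pi,v)\geq a-m$.
\end{lemma}

\begin{proof}
Let $X^\dagger$ be a copy of $X$ over $(\Pi,v,y(v)_a)$, independent of $X$. Then
\[
 \dd(X,X^\dagger,v\mid\Pi)=2\dd(X\mid\Pi)+1-s-\dd(y(v)_a\mid\Pi,v).
\]
Let $w(\cdot)=y(\cdot)-y^\dagger(\cdot)$, and define $r\leq a$ by $\delta^r\approx\delta^a+|w(u)|+\delta^s|w'(u)|$. Given $\Pi$, both curves determine $y(u)_r$. So \eqref{eq:submod} gives
\[
 \dd(X,X^\dagger\mid\Pi)\leq2\dd(X\mid\Pi)-(r-m).
\]
The bounds on $\zeta$ show that $|X-X^\dagger|\la\delta^{r-s}$, so $|w''|\la\delta^{r-s}$. If $r<a$, the bound $|w(v)|\leq\delta^a$ then forces $|w'|\approx\delta^{r-s}$ throughout $u_s$. In particular $r\geq s$, and the two curves confine $v$ to an interval of length $\la\delta^{a-r+s}$. Thus $\dd(v\mid X,X^\dagger,\Pi)\leq1-s-(a-r)$, which is also true when $r=a$. Add the last two bounds and compare with the first identity.
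\end{proof}

Let $\cL=\partial_y-\frac12\cD\partial_p$. By (P2), every $s$-plate satisfies
\begin{equation}\label{eq:two}
 \sup_{\cB_s}|\partial_p^3\cE_f|\la\delta^{a-2s-3b},\qquad\sup_{\cB_s}|\cL\cE_f|\la\delta^{a-3s-b}.
\end{equation}
We call the plate \emph{critical} if $s<a-b$ and at least one of these bounds holds with $\approx$. Let $s(a,b)$ be the infimum of the $s$ for which there is an $s$-plate. The infimum is attained. Indeed, take plates with parameters decreasing to $s(a,b)$, and select from the $i$th one a term satisfying (P1)--(P4) up to errors $1/i$ in exponents and dimensions. Since $X$ and $t$ are constant sequences, the selected terms form an $s(a,b)$-plate.

\begin{proposition}[Non-critical plates]\label{prop:extend}
If $(a,b)\in\cG$ has an $s$-plate that is not critical, then $s(a,b)<s$.
\end{proposition}

\begin{proposition}[Critical plates]\label{prop:critical}
It is impossible that every $(a,b)\in\cG$ has a critical $s(a,b)$-plate.
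\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
If the theorem fails, we obtain the set $\cG$. Each of its points has an $s(a,b)$-plate, which is critical by Proposition~\ref{prop:extend}. This contradicts Proposition~\ref{prop:critical}.
\end{proof}

\section{Non-critical plates}

Here we prove Proposition~\ref{prop:extend}. We first correct the plate so that (P2) holds with room to spare. We then find a coarse version of it that is valid for a longer time. In the resulting coordinates the curves are straight, and Lemma~\ref{lem:prism} supplies the longer plate.

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
Let $f$ be the given plate. If $s=a-b$, replace it by the constant plate.

\medskip
\noindent\textbf{Step 1: Correcting the plate.}
We claim that we can arrange
\begin{equation}\label{eq:slack}
 |\cE_f|\la\delta^{a-2s+\kappa}\quad\text{on }\cB_s,\qquad\text{for some }\kappa>0.
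\end{equation}
This is already true of the constant plate. If $s<a-b$, both bounds in \eqref{eq:two} hold with an extra factor $\delta^\kappa$, where $0<\kappa\leq s_0$. Write
\[
 \cE_f=A_0+2A_1p+A_2p^2+\cE^{(3)},
\]
where the $A_i$ depend on $(t,y)$ and $\cE^{(3)}$ is divisible by $p^3$. The first bound gives $|\cE^{(3)}|\la\delta^{a-2s+\kappa}$.

Let $(\hat t,\hat y)$ be the corner of $t_s\times y_c$. Define a polynomial $g$ by requiring that $g_{yy}=A_2$ everywhere, that $g_{tt}=A_0$ and $g_{ty}=A_1$ on $\{y=\hat y\}$, and that $g$ and $\nabla g$ vanish at the corner. Its coefficients are $\la1$, and $|g|\la\delta^a$ on $t_s\times y_c$. We have
\[
 \cE_f-\cE^{(3)}-\cD^2g=B_0+2B_1p,
\]
with $B_0=B_1=0$ on $\{y=\hat y\}$. A direct computation shows that $\cL\cD^2g=0$. The second bound therefore gives
\[
 (\partial_yB_0-\partial_tB_1)+p\,\partial_yB_1=O(\delta^{a-3s-b+\kappa})\qquad\text{on }\cB_s.
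\]
Integrating in $y$, we find first $|B_1|\la\delta^{a-2s-b+\kappa}$ and then $|B_0|\la\delta^{a-2s+\kappa}$. Truncate $g$ to degree $D$ at the corner. By \eqref{eq:perturb}, $f+g$ satisfies \eqref{eq:slack}. It is still an $s$-plate, because $g$ is determined by $(f,X_b,\cB_s)$.

\medskip
\noindent\textbf{Step 2: A coarse surface for a longer time.}
Let $\eta>0$ be small, and put $s'=s-\eta$ and $c'=c-\eta$. By Lemma~\ref{lem:short} we may assume $s'>s_0$. By \eqref{eq:slack} and \eqref{eq:zeta}, we have $|\cE_f|\la\delta^{a-2s'}$ on $\cB_{s'}$, and $|\zeta|\la\delta^{a-\eta}$ and $|\zeta'|\la\delta^{a-s}$ on $t_{s'}$.

We will find a number $\lambda$ with $\eta\leq\lambda\leq\min\{s_0,a-c'\}$ and an admissible $f_0$ such that
\begin{equation}\label{eq:f0}
 |f-f_0|\la\delta^{a-\lambda},\qquad|\cE_{f_0}|\la\delta^{a-2s'}\qquad\text{on }\cB_{s'},
\end{equation}
where $f_0$ is determined by $(X,t_{s'})$ and also by $(f,X_b,\cB_{s'})$. For the constant plate, take $\lambda=\eta$ and round $f$ to a multiple of $\delta^{a-\eta}$.

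Suppose then that $c<a$. Let $(t^*,f^*)$ be a copy of $(t,f)$ over $(X,t_{s'})$, independent of $(t,f)$. Apply Lemma~\ref{lem:transport} with $(a-\eta,s')$ in place of $(a,s)$, with $u=t^*$, $v=t$, $m=c$, and with $\Pi=(f^*,X_b,t^*,y(t^*)_c)$. Since $\Pi$ determines $y_{c'}$, the lemma shows that $f^*(t,\cdot)$ is a $2\eta$-full arc at scales $(a,c')$. So is $f(t,\cdot)$. By Lemma~\ref{lem:unique},
\[
 |f-f^*|\la\delta^{a-C\eta}\qquad\text{on }\{t\}\times y_{c'}.
\]
By (P3), $t$ is generic in $t_s$ over $(X,f,f^*,\cB_{s'})$. Rescale $y_{c'}$ to unit length, expand $f-f^*$ in the rescaled variable, and apply Lemma~\ref{lem:poly} to each coefficient. This extends the bound to $t_s\times y_{c'}$. With a larger $C$, it then holds on $t_{s'}\times y_{c'}$. Put $\lambda=C\eta$, which lies in the required range for small $\eta$.

Rescale $t_{s'}\times y_{c'}$ to the unit square and round the coefficients of $f$ to multiples of $\delta^{a-\lambda}$. Call the result $\bar f$. Given $(X,t_{s'})$, it is determined by each of the independent objects $f$ and $f^*$. By \eqref{eq:submod}, it is determined by $(X,t_{s'})$ alone. The polynomial $f$ is admissible, lies within $O(\delta^{a-\lambda})$ of $\bar f$, and satisfies the second bound in \eqref{eq:f0}. By (D3), some $f_0$ determined by $(\bar f,X_b,\cB_{s'})$ has the same three properties.

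\medskip
\noindent\textbf{Step 3: Straightening.}
Now let $\Pi=(f_0,X_b,\cB_{s'})$. It is determined by $(X,t_{s'})$ and also by $(X_b,Y_a,t)$. With $(\hat t,\hat y)$ now the corner of $t_{s'}\times y_{c'}$, introduce the coordinates
\[
 T=\frac{t-\hat t}{\delta^{s'}},\qquad U=\frac{y-\hat y}{\delta^{c'}},\qquad V=\frac{z-f_0(t,y)}{\delta^{a-\lambda}}.
\]
Along $X$, the functions $U,V$ and their first $T$-derivatives are $\la1$. By \eqref{eq:zeta} and \eqref{eq:f0}, their second derivatives are $\la\delta^\lambda+\delta^{s'}\la\delta^\lambda$. So the curve is $O(\delta^\lambda)$-close in $C^1$ to its tangent line $L$ at $T=0$.

Since $\dd(t\mid X,\Pi)=1-s'$, Lemma~\ref{lem:prism} applies. It gives $W=(L_0,B)$, determined by $(X,t_{s'})$ and also by $(X_b,Y_a,t)$. Put $\Xi=L(T)_\lambda$. Given $(T_\lambda,\Pi)$, the time $t$ is independent of $X$. Therefore
\[
 \dd(\Xi\mid W,\Pi,t)=2\lambda-\lambda_1-\lambda_2.
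\]
By (P1) and \eqref{eq:f0}, the objects $\Pi$ and $\Xi$, and hence $W$, are determined by $(f,X_b,y_{c'+\lambda},t)$. So (P4) gives $\dd(y_a\mid\Xi,W,\Pi,t)\geq a-c'-\lambda$. As $(Y_a,\Pi,t)$ determines $\Xi$, we may add these to obtain
\begin{equation}\label{eq:lower}
 \dd(Y_a\mid W,\Pi,t)\geq a-c'+\lambda-\lambda_1-\lambda_2.
\end{equation}

The $U$-slope of $L$ is $\delta^{-b}p+O(\delta^\lambda)$. If the projection of $B$ to the $U$-axis were shorter than a positive power of $\delta$, then $W$ would determine $p_r$ for some $r>b$, contrary to \eqref{eq:active}. So this projection has length $\approx1$. It follows that $\lambda_1=0$, and that $W$ determines an affine function $\ell$ with coefficients $\la1$ such that $|V-\ell(T,U)|\la\delta^{\lambda_2}$ along $L$ for $0\leq T\leq1$. Put
\[
 f_1=f_0+\delta^{a-\lambda}\ell(T,U),\qquad\vartheta=\lambda-\lambda_2.
\]
The polynomial $f_1$ is admissible because $\lambda\leq a-c'$, and $|z-f_1(t,y)|\la\delta^{a-\vartheta}$. Hence, by \eqref{eq:sparse},
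\[
 \dd(Y_a\mid W,\Pi,t)\leq(a-\vartheta-c')+\beta\vartheta.
\]
Comparison with \eqref{eq:lower} gives $2\vartheta\leq\beta\vartheta$, so $\vartheta=0$.

We conclude that $f_1$ is an $s'$-plate. Property (P1) holds because $V-\ell$ is affine and $O(\delta^\lambda)$ along $L$. Property (P2) follows from \eqref{eq:perturb} and \eqref{eq:f0}, since $\cD^2(f_1-f_0)=0$ and $\lambda\leq s'$. Property (P3) is inherited from $W$ and $\Pi$, and (P4) follows from \eqref{eq:lower}.
\end{proof}

\section{Critical plates}

It remains to prove Proposition~\ref{prop:critical}. Suppose that a critical $s(a,b)$-plate has been chosen for every $(a,b)\in\cG$, and let $\sigma_{a,b}=f_y(t,y)$ be its slope. We first show that $s(a,b)$ is locally given by one of two explicit affine functions. We then exclude each of them.

\subsection{The two invariants}

Write $P$ for the velocity variable of $F$, and a dot for differentiation along solutions. For a state $\omega=(t,Y,P)$ and a slope $\sigma$, put $e=(1,\sigma)$, $\mathbf n=(-\sigma,1)$ and
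\[
 I_k(\omega,\sigma):=\mathbf n\cdot(e\cdot\partial_P)^kF,\qquad
 R(\omega,\sigma):=\mathbf n\cdot\big(F_Y-\tfrac12\dot F_P+\tfrac14F_P^2\big)e.
\]
The functions $I_2,I_3,R$ are unchanged when a fixed solution is subtracted, so they do not depend on $b$. At the state tangent to the graph of $f$, with $\sigma=f_y$ and $\cE=\cE_f$, we have
\begin{equation}\label{eq:inv}
\begin{gathered}
 \partial_p^2\cE=I_2-2f_{yy},\qquad\partial_p^3\cE=I_3,\\
 \cL\cE=R+O\big(|\cE|+|\partial_p\cE|+\delta^b|\partial_p^2\cE|\big).
\end{gathered}
\end{equation}
The first two identities are immediate. For the third, let $k=\cD f_y$ and $\widetilde\cD=\cD+F_1\partial_p$. Then
\[
 \partial_p\cE=\mathbf n\cdot F_Pe-2k,\qquad
 \partial_y\cE=\mathbf n\cdot F_Ye+k\,\mathbf n\cdot F_P(0,1)-\widetilde\cD k,
\]
and so
\[
 \partial_y\cE-\tfrac12\widetilde\cD\partial_p\cE=\mathbf n\cdot\big(F_Y-\tfrac12\widetilde\cD F_P\big)e+\tfrac k2\operatorname{tr}F_P.
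\]
Now substitute $2k=\mathbf n\cdot F_Pe-\partial_p\cE$, and use $\widetilde\cD F_P=\dot F_P+O(|\cE|)$ and the Cayley--Hamilton identity $(\operatorname{tr}F_P)\,\mathbf n\cdot F_Pe=\mathbf n\cdot F_P^2e$.

From now on $\omega$ is the state of $X$ at time $t$. Define $\kappa_1(\sigma),\kappa_2(\sigma)\in[0,\infty]$ by $|I_3(\omega,\sigma)|\approx\delta^{\kappa_1(\sigma)}$ and $|R(\omega,\sigma)|\approx\delta^{\kappa_2(\sigma)}$, where $\infty$ means smaller than every power of $\delta$. Put
\[
 S_1(a,b,\sigma)=\frac{a-3b-\kappa_1(\sigma)}2,\qquad S_2(a,b,\sigma)=\frac{a-b-\kappa_2(\sigma)}3.
\]

\begin{lemma}[The length of a critical plate]\label{lem:length}
There are $(a,b)\in\cG$, $j\in\{1,2\}$ and $\kappa<\infty$ such that, for all $(a',b')\in\cG$ near $(a,b)$,
\[
 \kappa_j(\sigma_{a',b'})=\kappa,\qquad s(a',b')=S_j(a',b',\sigma_{a',b'}).
\]
\end{lemma}

\begin{proof}
Let $f$ be the chosen plate at any $(a,b)\in\cG$, and put $\Pi=(f,X_b,\cB_s)$. By (P3), $t$ is generic in $t_s$ over $\Pi$. By (P4), the left endpoint of $y_a$ is generic in $y_c$ over $(\Pi,t)$. By (P3) and \eqref{eq:active}, $p$ is generic in $p_b$ over $(\Pi,t,y_a)$. Applying Lemma~\ref{lem:poly} to one variable at a time, we see that every polynomial determined by $\Pi$ has size at $(t,y,p)$ comparable to its supremum on $\cB_s$. Here replacing the endpoint by $y$ causes only a relative error $O(\delta^{a-c})$.

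So \eqref{eq:two} may be read at this point. By (P1), the tangent state is within $O(\delta^{a-s})$ of $\omega$, and the error in \eqref{eq:inv} is $O(\delta^{a-2s-b})$. These errors are smaller than the corresponding bounds in \eqref{eq:two} by a positive power of $\delta$. Since the plate is critical,
\begin{equation}\label{eq:max}
 s(a,b)=\max_{j=1,2}S_j(a,b,\sigma_{a,b}).
\end{equation}

Let $(a',b')\in\cG$ satisfy $|a-a'|,|b-b'|\leq\vartheta<s_0/8$. Denote the two lengths by $s,s'$ and the slopes by $\sigma,\sigma'$, and put $\bar s=\max\{s,s'\}$. Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:slopes}
 |\sigma-\sigma'|\la\delta^{\min\{a,a'\}-\max\{c,c'\}}\leq\delta^{a-b-\bar s-2\vartheta};
\end{equation}
the first bound is trivial if its exponent is not positive. Thus, for each $j$, either $\kappa_j(\sigma)=\kappa_j(\sigma')$, or both $S_j(a',b',\sigma)$ and $S_j(a',b',\sigma')$ are at most $(\bar s+4\vartheta)/2<3\bar s/4$. By \eqref{eq:max},
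\[
 \max_jS_j(a',b',\sigma')=s',\qquad\max_jS_j(a',b',\sigma)\geq s-2\vartheta>3s/4.
\]
One of these maxima exceeds $3\bar s/4$. Hence they are equal and are attained at the same indices, and $\kappa_j(\sigma)=\kappa_j(\sigma')$ for those indices.

We can choose $(a',b')\in\cG$ off the line $S_1(\cdot,\cdot,\sigma)=S_2(\cdot,\cdot,\sigma)$. At that point only one index attains the maximum. Rename the point $(a,b)$ and apply the preceding paragraph once more.
\end{proof}

Fix the data given by the lemma, and put $s=s(a,b)$ and $c=b+s<a$.

\subsection{The case $j=1$}

In this case curves through the same point produce full arcs with different curvatures.

Let $f$ be the plate at $(a,b)$, with slope $\sigma$. Since $(a,b)$ is a density point, we can choose $(a',b')\in\cG$ very close to it with $a'\leq a$ and $b'>b$. Let $g$ be the plate at $(a',b')$. The formula for $s(a',b')$ says that $a'-2c'=\kappa+b'$. By (P2), $|\partial_p^2\cE_g|\la\delta^{a'-2c'}$. Together with (P1), \eqref{eq:inv} and \eqref{eq:slopes}, this gives
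\[
 2g_{yy}(t,y)=I_2(\omega,\sigma)+O(\delta^{\kappa+b'}).
\]

Let $(X^\dagger,g^\dagger)$ be a copy of $(X,g)$ over $(f,X_b,Y_a,t)$, independent of $(X,g)$. The last estimate holds for the copy as well. Both $g(t,\cdot)$ and $g^\dagger(t,\cdot)$ are $0$-full arcs at scales $(a',c')$. By Lemma~\ref{lem:unique}, their second derivatives differ by $O(\delta^{a'-2c'})$. Hence $I_2(\omega^\dagger,\sigma)-I_2(\omega,\sigma)=O(\delta^{\kappa+b'})$. Both curves satisfy (P1) for $f$, so \eqref{eq:inv} turns this into
\[
 \partial_p^2\cE_f(t,y,p^\dagger)-\partial_p^2\cE_f(t,y,p)=O(\delta^{\kappa+b'}).
\]
The left side is a polynomial in $p^\dagger$ determined by $(X,f,t)$, and its derivative at $p$ has size $\approx\delta^\kappa$. By \eqref{eq:active} and independence, $p^\dagger$ is generic in $p^\dagger_b$ over $(X,f,t)$. So Lemma~\ref{lem:poly} shows that the left side has size $\ga\delta^{\kappa+b}$. This contradicts $b'>b$.

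\subsection{The case $j=2$}

Now the curvature $R$ rotates an arc as it is carried along the curves. We carry arcs from one time to another and back, and find that the two rotations are incompatible. On $\cG$ near $(a,b)$ we have
\[
 s(a',b')=\frac{a'-b'-\kappa}3,\qquad b'+s(a',b')=\frac{a'+2b'-\kappa}3.
\]
Let $M$ be a large constant and let $\eta\to0$. By density, $\cG$ contains points
\[
 (a^+,b^-)=(a+6\eta,b-6\eta)+o(\eta),\qquad(a^-,b^+)=(a-3M\eta,b+M\eta)+o(\eta).
\]
Let $f$ and $f^-$ be their plates. Both have width larger than $\delta^c$. The plate $f$ has time exponent $s^+=s+4\eta+o(\eta)$.

\medskip
\noindent\textbf{Step 1: Fixing the velocity.}
We claim that the arc of $f$ stays almost full when the velocity is specified much more accurately. Precisely, if $\Pi=(f,X_{b^+},y_c,t)$, then
\begin{equation}\label{eq:stillfull}
 \dd(y_a\mid\Pi)\geq a-c-\epsilon,\qquad\epsilon=o(\eta).
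\end{equation}
Put $A=(f,X_{b^-},y_c)$ and $B=(f^-,X_{b^+},y_c)$. By (P1), (P3) and (P4),
\[
 \dd(A\mid t)=H(a^+,b^-)-(a^+-c),\qquad\dd(B\mid t)=H(a^-,b^+)-(a^--c).
\]
Let $\Gamma$ consist of $X_{b^-}$, $y_c$, and the arc $f(t,\cdot)$ rounded to precision $\delta^{a^-}$ on $y_c$. Given $t$, it is determined by $A$. By Lemma~\ref{lem:unique} at scales $(a^-,c)$, it is also determined by $B$. Since $(\Gamma,y_{a^-},t)$ determines $Y_{a^-}$, we have $\dd(\Gamma\mid t)\geq H(a^-,b^-)-(a^--c)$. By \eqref{eq:submod} and the differentiability of $H$ at $(a,b)$,
\begin{align*}
 \dd(A,B\mid t)&\leq H(a^+,b^-)+H(a^-,b^+)-H(a^-,b^-)-(a^+-c)\\
 &=H(a^+,b^+)-(a^+-c)+o(\eta).
\end{align*}
On the other hand, $H(a^+,b^+)\leq\dd(A,B\mid t)+\dd(y_{a^+}\mid A,B,t)$. Hence $\dd(y_{a^+}\mid A,B,t)\geq a^+-c-o(\eta)$, which implies \eqref{eq:stillfull}.

\medskip
\noindent\textbf{Step 2: Carrying the arc to another time.}
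We work in the coordinates attached to $b^-$. Put $s'=s-\eta$ and $\cE=\cE_f$. For $f$, the plate conditions and Lemma~\ref{lem:length} give
\begin{equation}\label{eq:initial}
\begin{gathered}
 |\zeta(t)|\la\delta^a,\qquad|\zeta'(t)|\la\delta^{a-s'},\\
 |\partial_p\cE(t,y,p)|\la\delta^{a-c-s'},\qquad|\cL\cE(t,y,p)|\approx\delta^\kappa=\delta^{a-c-2s}.
\end{gathered}
\end{equation}
The sides of the box $\cB_{s'}$ attached to $b^-$ differ from $\delta^s,\delta^c,\delta^b$ by factors at most $\delta^{-C\eta}$, and $|\cE|\la\delta^{a-2s-C\eta}$ on it. Here and below $C$ is independent of $M$. By \eqref{eq:zeta}, $|\zeta|+|\zeta'|\la\delta^{a-s-C\eta}$ on $t_{s'}$.

Let $(t^*,f^*)$ be a copy of $(t,f)$ over $(X,t_{s'})$, independent of $(t,f)$. By \eqref{eq:zeta} and \eqref{eq:initial},
\[
 \zeta(t^*)=\int_t^{t^*}(t^*-u)\,\cE(u,y(u),p(u))\,du+O(\delta^a).
\]
The object $\Pi$ determines a number $\hat p$ with $p(u)=\hat p+O(\delta^{b^+})$ on $t_{s'}$. Define an admissible polynomial, determined by $(\Pi,t^*)$, by
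\[
 G(w):=\int_t^{t^*}(t^*-u)\,\cE\big(u,w+\hat p(u-t^*),\hat p\big)\,du.
\]
When $w=y(t^*)$, the last two arguments differ from $y(u)$ and $p(u)$ by $O(\delta^{c+(M-2)\eta})$ and $O(\delta^{b+(M-2)\eta})$. For large $M$ we conclude that
\begin{align*}
 G(y(t^*))&=\zeta(t^*)+O(\delta^a),\\
 G'(y(t^*))&=\int_t^{t^*}(t^*-u)\,\partial_y\cE\,du+O(\delta^{a-c}).
\end{align*}
From here on, functions of $(t,y,p)$ are evaluated along the curve $X$.

By \eqref{eq:stillfull} and Lemma~\ref{lem:transport}, $\dd(y(t^*)_a\mid\Pi,t^*)\geq a-c-\epsilon$. Also $(\Pi,t^*)$ determines $y(t^*)_c$. Thus $f(t^*,\cdot)+G$ is an $\epsilon$-full arc for $(X,t^*)$ at scales $(a,c)$. So is $f^*(t^*,\cdot)$. With $g=f^*-f$, Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:gG}
 |g(t^*,\cdot)-G|\la\delta^{a-C\epsilon}\qquad\text{on }y(t^*)_c.
\end{equation}
Put $k(u)=g_y(u,y(u))$ and $\cE^*=\cE_{f^*}$, and write $\equiv$ for equality up to $O(\delta^{a-c-C\epsilon})$. Differentiating \eqref{eq:gG} gives the first relation below. The second follows by exchanging $(t,f)$ and $(t^*,f^*)$, each of which is an independent copy of the other:
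\begin{equation}\label{eq:both}
 k(t^*)\equiv\int_t^{t^*}(t^*-u)\,\partial_y\cE\,du,\qquad
 -k(t)\equiv\int_t^{t^*}(u-t)\,\partial_y\cE^*\,du.
\end{equation}

\medskip
\noindent\textbf{Step 3: Comparing the two directions.}
By \eqref{eq:gG}, $|g(t^*,\cdot)|\la\delta^{a-C\eta}$ on the $y$-side of $\cB_{s'}$. The time $t^*$ is generic in $t^*_{s^+}$ over $(X,t,f,f^*)$. As in Step~2 of Section~4, it follows that $|g|\la\delta^{a-C\eta}$ on $\cB_{s'}$. Apply \eqref{eq:perturb}, differentiate, and use $|y''|\lesssim\delta^{b^-}$. Along $X$ we obtain
\begin{align*}
 \partial_y\cE^*&=\partial_y\cE-k''+O(\delta^{a-c-s-C\eta}),\\
 \partial_p\cE^*&=\partial_p\cE-2k'+O(\delta^{a-c-C\eta}),\\
 \tfrac{d}{du}\partial_p\cE&=\cD\partial_p\cE+O(\delta^{a-c-s-C\eta}).
\end{align*}
Let $\tau=t^*-t$. In what follows, the first and third errors are multiplied by $\tau^2$ and the second by $\tau$. Each thus contributes $O(\delta^{a-c+s-C\eta})$, which is negligible.

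Add the two relations in \eqref{eq:both} and use
\[
 \int_t^{t^*}(u-t)k''(u)\,du=\tau k'(t^*)-k(t^*)+k(t).
\]
The terms $k(t^*)-k(t)$ cancel, leaving
\[
 \tau\int_t^{t^*}\partial_y\cE\,du\equiv\tau k'(t^*).
\]
By \eqref{eq:initial} and its analogue for the copy, $\tau\,\partial_p\cE|_{u=t}\equiv0$ and $\tau\,\partial_p\cE^*|_{u=t^*}\equiv0$. Hence
\[
 \tau k'(t^*)\equiv\frac\tau2\Big[\partial_p\cE\Big]_{u=t}^{u=t^*}\equiv\frac\tau2\int_t^{t^*}\cD\partial_p\cE\,du.
\]
We have shown that
\begin{equation}\label{eq:final}
 \Big|\tau\int_t^{t^*}\cL\cE\,du\Big|\la\delta^{a-c-C\epsilon}.
\end{equation}

The expression on the left is, up to $O(\delta^2)$, a polynomial in $t^*$ determined by $(X,t,f)$. By \eqref{eq:initial}, its coefficient of $\tau^2$ has size $\approx\delta^{a-c-2s}$. Since $t^*$ is generic in $t_{s'}$ over $(X,t,f)$, Lemma~\ref{lem:poly} bounds the left side of \eqref{eq:final} from below by $\delta^{a-c-2\eta}$. Thus $2\eta\leq C\epsilon=o(\eta)$, which is false for small $\eta$.

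Both cases are impossible. This proves Proposition~\ref{prop:critical}, and with it Theorems~\ref{thm:measure} and~\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{BB} M.~Bays and E.~Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem{Bourgain} J.~Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem{CPZ} A.~Cohen, C.~Pohoata and D.~Zakharov, \emph{Lower bounds for incidences}, Invent. Math. \textbf{240} (2025).

\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang and D.~Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{DGG} S.~Dai, L.~Gong and S.~Guo, \emph{The (local) geometry of oscillatory integrals on manifolds: Dimension three}, arXiv:2606.12927.

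\bibitem{DGGZ} S.~Dai, L.~Gong, S.~Guo and R.~Zhang, \emph{Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems}, Camb. J. Math. \textbf{12} (2024).

\bibitem{Du1} J.~Du, \emph{Restricted Marstrand's projection theorem for general families of linear subspaces}, arXiv:2510.16671.

\bibitem{Du2} J.~Du, \emph{A fraction dimensional Kakeya compression}, arXiv:2610.05404.

\bibitem{FO} K.~F\"assler and T.~Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. London Math. Soc. \textbf{109} (2014).

\bibitem{Fels} M.~E. Fels, \emph{The equivalence problem for systems of second-order ordinary differential equations}, Proc. London Math. Soc. \textbf{71} (1995).

\bibitem{GGGHMW} S.~Gan, S.~Guo, L.~Guth, T.~L.~J. Harris, D.~Maldague and H.~Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.

\bibitem{GGW} S.~Gan, S.~Guo and H.~Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. \textbf{12} (2024); arXiv:2211.09508.

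\bibitem{GGNSZ} S.~Guo, L.~Guth, A.~Nadjimzadah, M.~Shen and R.~Zhang, \emph{Curved Kakeya problems and the projective geometry of paths}, arXiv:2607.27629.

\bibitem{GLX} S.~Guo, D.~Liu and Y.~Xi, \emph{Curved Kakeya sets for generic phases in odd dimensions}, arXiv:2508.17706.

\bibitem{GWZ} L.~Guth, H.~Wang and J.~Zahl, \emph{A streamlined proof of the Kakeya set conjecture in $\R^3$}, arXiv:2601.14411.

\bibitem{Hr} E.~Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. \textbf{54} (2013).

\bibitem{JO} S.~Jeon and C.~Oh, \emph{Positive measure for restricted projections along smooth non-degenerate curves}, arXiv:2608.21822.

\bibitem{KOV} A.~K\"aenm\"aki, T.~Orponen and L.~Venieri, \emph{A Marstrand-type restricted projection theorem in $\R^3$}, arXiv:1708.04859.

\bibitem{Mattila} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

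\bibitem{Nad1} A.~Nadjimzadah, \emph{New curved Kakeya estimates}, arXiv:2503.15760.

\bibitem{Nad2} A.~Nadjimzadah, \emph{Bourgain's condition, sticky Kakeya, and new examples}, arXiv:2511.10918.

\bibitem{Nad3} A.~Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets}, arXiv:2609.06299.

\bibitem{PYZ} M.~Pramanik, T.~Yang and J.~Zahl, \emph{A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$}, arXiv:2207.02259.

\bibitem{Sogge} C.~D. Sogge, \emph{Concerning Nikodym-type sets in 3-dimensional curved spaces}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem{WZ} H.~Wang and J.~Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\end{thebibliography}

\end{document}
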